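\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\K{\mathcal K}
\def\L{\mathcal L}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\O{\mathcal O}
\def\X{\mathcal X}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\eps{\varepsilon}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{K-stability of pairs near the critical angle}
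\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a smooth ample divisor in a projective manifold $X$, polarized by $\O(D)$. If the average scalar curvature of $D$ is nonnegative, we prove that $(X,D)$ is K-semistable at the critical angle exactly when $D$ is K-semistable. If moreover $D$ is uniformly K-stable, then for slightly larger angles the pair is uniformly K-stable and carries cone metrics of constant scalar curvature. For negative curvature we disprove a conjecture of J.~Sun and S.~Sun in every dimension $\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n\ge2$, let $D\subset X$ be a smooth ample divisor, and let $L=\O_X(D)$. Donaldson \cite{Do} defined a notion of K-stability for such pairs, depending on a real parameter $\beta$. For $0<\beta\le1$ it is meant to detect constant scalar curvature K\"ahler (cscK) metrics with cone angle $2\pi\beta$ along $D$. Put
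$$V=L^n,\qquad \sigma=-\frac{(K_X+D)\cdot L^{n-1}}{V},\qquad \beta_*=\frac{\sigma}{n}.$$
The average scalar curvature of $(D,L)$ is $(n-1)\sigma$, and we call $\beta_*$ the \emph{critical angle}. When $D$ is anticanonical, so that $\beta_*=0$, S.~Sun \cite{Su} proved that the pair is strictly K-semistable for $\beta=0$ and K-unstable for $\beta<0$.

Much more is known when $K_X$ is proportional to $L$. Odaka--Sun \cite{OS} treated the case $\sigma\le0$ algebraically, and Berman \cite{Be} produced K\"ahler--Einstein metrics of small angle. For $\sigma>0$, Li--Sun \cite{LS} found the obstruction $\beta\ge\beta_*$. Zhang--Zhou \cite{ZZ} proved semistability on $[\beta_*,1]$ when $X$ and $D$ are K-semistable, and Biquard--Guenancia \cite{BG} constructed K\"ahler--Einstein metrics with angle slightly above $\beta_*$.

For a general polarization, Aoi--Hashimoto--Zheng \cite{AHZ} showed that the pair is K-unstable for $\beta<\beta_*$. J.~Sun and S.~Sun \cite{SS} observed that the proof in \cite{Su} works whenever $D$ has a scalar-flat metric in $c_1(L)$. They conjectured that the pair is K-semistable for $\beta=0$ whenever $D$ is cscK and $\sigma\le0$ \cite[Conjecture 1.1]{SS}; see also \cite{Ao}. They viewed this as an inversion of adjunction for K-stability, and asked whether its algebraic counterpart could be proved directly. The following theorem determines for which $\sigma$ inversion of adjunction holds. The Futaki invariant $\DF_\beta$ and the norm $J$ are recalled in the next section.

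\begin{thm}\label{main}
\begin{enumerate}
\item Suppose $\sigma\ge0$. Then $(X,D)$ is K-semistable with angle $\beta_*$ if and only if $(D,L)$ is K-semistable. It is never K-stable with angle $\beta_*$, and it is K-unstable for $\beta<\beta_*$.
\item Suppose $\sigma\ge0$ and $(D,L)$ is uniformly K-stable. Then there is $\eps_0>0$ such that for $\beta_*\le\beta\le\beta_*+\eps_0$ every test configuration satisfies
$$\DF_\beta\ \ge\ (\beta-\beta_*)\,J .$$
Equality holds for the degeneration of $X$ to the cone over $D$.
\item For every $n\ge2$ and every rational $\sigma<0$ there is a pair with these invariants such that $D$ has a cscK metric in $c_1(L)$, but $(X,D)$ is K-unstable for all $\beta\ge0$. In particular \cite[Conjecture 1.1]{SS} is false.
\end{enumerate}
\end{thm}

Only the last sentence of (1) was known in this generality. The hypothesis in (2) cannot be weakened to the existence of a cscK metric on $D$; see Remark \ref{sharp}. Since $\DF_\beta$ is affine in $\beta$, we obtain the following.

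\begin{cor}\label{interval}
Suppose $\sigma\ge0$ and both $(X,L)$ and $(D,L)$ are K-semistable. Then the angles $\beta\le1$ for which $(X,D)$ is K-semistable form the interval $[\beta_*,1]$. If one of the two is uniformly K-stable, then so is the pair for all $\beta\in(\beta_*,1)$.
\end{cor}

Part (2) also extends the existence theorems of \cite{Be,BG} beyond the K\"ahler--Einstein setting.

\begin{cor}\label{metric}
Suppose $D$ has a cscK metric of nonnegative scalar curvature in $c_1(L)$, and no nonzero holomorphic vector field with a zero. Then for all $\beta>\beta_*$ close to $\beta_*$, the class $c_1(L)$ on $X$ contains a cscK metric with cone angle $2\pi\beta$ along $D$.
\end{cor}

The proof of Theorem \ref{main} is algebraic. We slice a test configuration by the order of vanishing along $D$, using restricted volumes, in the spirit of Abban--Zhuang \cite{AZ}. This expresses $\DF_{\beta_*}$ as an integral over the slices plus a convexity term with the sign of $\sigma$. The slices need not be finitely generated. We control them by a small perturbation in the direction of the canonical class, an idea close to the log discrepancy models of Darvas--Zhang \cite{DZ}, together with the extension theorem of Hacon--McKernan. For (2) a further gain is needed. It comes from the fact that the quadrics defining $D$ cannot all lift to relations on $X$, unless $D$ is a projective space. Corollary \ref{metric} uses in addition the recent work of Trusiani \cite{Tr} and the existence theorem of Zheng \cite{Zh}.

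\section{K-stability of polarized pairs}

A \emph{test configuration} $(\X,\L)$ is a flat $\C^*$-equivariant family over $\C$, with a relatively ample $\Q$-line bundle and with general fibre $(X,L)$. Let $\D$ be the closure of the orbit of $D$. Test configurations correspond to finitely generated filtrations of the section ring, and our weights are the jumping numbers of the filtration. Write the dimension and the total weight of $H^0(\X_0,k\L)$ as
$$a_0k^n+a_1k^{n-1}+\cdots,\qquad b_0k^{n+1}+b_1k^n+\cdots,$$
and let $\tilde b_0k^n$ be the leading term of the total weight of $H^0(\D_0,k\L)$. Here $2a_1/a_0=n(\sigma+1)$.

\begin{defi}
The \emph{Futaki invariant with angle $\beta$} is
\begin{equation}\label{fut}
\DF_\beta=\frac1{a_0}\Big(n(\sigma+1)b_0-2b_1+(1-\beta)(\tilde b_0-nb_0)\Big).
\end{equation}
\end{defi}

This is the invariant of \cite{Su} divided by $a_0$. Taking $\beta=1$ gives the usual invariant $\DF=2(a_1b_0-a_0b_1)/a_0^2$.

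We recall some facts from \cite{BHJ}. Normalization does not increase $\DF_\beta$. We may therefore compactify over $\P^1$ and pull back to a resolution, on which $\L$ is relatively semiample. So we assume that $\X$ and $\D$ are smooth, and that there is an equivariant morphism $\pi:\X\to X\times\P^1$ which is an isomorphism away from the fibre over $z=0$. We call such an $\X$ a \emph{model}, and likewise for $D$. Pullbacks of classes are omitted from the notation, $F$ is the class of a fibre, and \emph{vertical} means supported on the central fibre. Then $\L=L+Z$ with $Z$ vertical. With $\K=K_{\X/\P^1}+\D$ we have
\begin{equation}\label{int}
V\cdot\DF_\beta=(\K-\beta\D)\cdot\L^n+\frac{n(\sigma+\beta)}{n+1}\L^{n+1}.
\end{equation}
Let $T(\L)$ be the coefficient of $Z$ along the strict transform of $X\times\{0\}$. It is the largest normalized weight. Put
$$E(\L)=\frac{\L^{n+1}}{(n+1)V}=\frac{b_0}{a_0},\qquad J=T-E\ge0 .$$
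The same definitions apply to a test configuration $\A=L+Y$ for $(D,L)$. In that case $E(\A)=\A^n/(nV)$ and
\begin{equation}\label{intD}
V\cdot\DF(\A)=K_{\D/\P^1}\cdot\A^{n-1}+(n-1)\sigma V E(\A).
\end{equation}

\begin{defi}
The pair is \emph{K-semistable} with angle $\beta$ if $\DF_\beta\ge0$ for all test configurations, and \emph{K-unstable} otherwise. It is \emph{K-stable} if in addition $\DF_\beta>0$ whenever $J>0$. It is \emph{uniformly K-stable} if $\DF_\beta\ge\delta J$ for some fixed $\delta>0$. The same terms apply to $(X,L)$ and $(D,L)$, using $\DF$.
\end{defi}

Intersection numbers of relatively nef classes do not decrease when the classes are increased by effective vertical divisors and remain relatively nef. For relatively nef $\A=L+Y$ and $\B=L+Y'$ on a model of $D$, the negativity lemma and the concavity of $E$ give
\begin{equation}\label{basic}
Y\le T(\A)\,\D_0,\qquad n\,\A^{n-1}\cdot(\B-\A)\ge\B^n-\A^n .
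\end{equation}

Let $\xi=H+Y$, where $H$ is a class on $X$ and $Y$ is a vertical $\R$-divisor. An effective $\Q$-divisor $B\sim_\Q H$ on $X$ \emph{has weight $\ge\lambda$ in $\xi$} if $\pi^*B+Y\ge\lambda\X_0$. We use the same term for sections of $H$. When $H$ is integral, $H^0(\X,H+\lfloor Y\rfloor)$ is spanned by the $z^{-i}f$, where $i\ge0$ and $f$ has weight $\ge i$.

Write $\X_0=\sum b_\Gamma\Gamma$, and let $v_\Gamma$ be the restriction of $b_\Gamma^{-1}\ord_\Gamma$ to $\C(X)$. It is trivial or a multiple of a divisorial valuation. If $A\ge0$ denotes the log discrepancy of $(X,D)$, then
\begin{equation}\label{disc}
\K=K_X+D+Y_\K,\qquad \ord_\Gamma Y_\K=b_\Gamma A(v_\Gamma)+b_\Gamma-1 .
\end{equation}

We write $G(\xi)=\vol_{\X|\D}(\xi)$ for the restricted volume. It is defined on the open convex cone of big classes whose augmented base locus $\mathbf B_+$ does not contain $\D$. We use the following results.

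\smallskip
(V1) \cite{ELMNP,LM} $G$ is homogeneous of degree $n$ and $G^{1/n}$ is concave. So $G$ is locally Lipschitz and has one-sided directional derivatives $\partial_\zeta G$.

\smallskip
(V2) \cite{BFJ,ELMNP} Suppose that on some blow-up $\xi$ is the sum of a nef class $\N$ and an effective divisor not containing $\D$. Then $G(\xi)\ge\N^n\cdot\D$. The value $G(\xi)$ is attained in the limit by the normalized moving parts of large multiples of $\xi$.

\smallskip
(V3) \cite{BFJ} On the big cone, $\vol$ is $C^1$ with differential $(n+1)\langle\xi^n\rangle$, where the positive product $\langle\xi^n\rangle$ equals $\xi^n$ for nef $\xi$. On the domain of $G$ we have $\langle\xi^n\rangle\cdot\D=G(\xi)$.

\smallskip
(HM) \cite{HM}, in the form \cite[Theorem 1.0.1]{CHKLM}. Let $S+\Delta$ be an effective simple normal crossing $\Q$-divisor on a projective manifold $W$. Assume that $S$ is prime, $\lfloor\Delta\rfloor=0$, $\Delta$ is big, and $S\not\subset\operatorname{Supp}\Delta\cup\mathbf B_+(\Delta)$. Assume also that the stable base locus of $K_W+S+\Delta$ contains no intersection of components of $S+\Delta$. Then for sufficiently divisible $q$, every section of $q(K_S+\Delta|_S)$ extends to $W$.

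\section{Proof of the main theorem}

We begin with the statements about instability.

\subsection*{Lifting test configurations from $D$}
Let $s$ be the section defining $D$, and put $R=\bigoplus_k H^0(X,kL)$ and $\bar R=R/sR$. The ring $\bar R$ agrees with the section ring of $(D,L)$ in large degrees.

Let $\A$ be a normal ample test configuration for $(D,L)$. After a base change and normalization, which preserve the condition $\DF(\A)<0$, we may assume that $\A$ is an integral Weil divisor. It then defines a finitely generated filtration of $\bar R$. By Riemann--Roch on a normal variety, its total weight in degree $j$ is
$$\bar w_j=\bar b_0j^n+\bar b_1j^{n-1}+O(j^{n-2})$$
for all $j$, not only for divisible $j$.

Choose homogeneous generators $\bar f_i$ of this filtration, and lift them to $f_i\in R$. Give $f_i$ the weight of $\bar f_i$, and give $s$ weight $0$. This generates a filtration of $R$. The relations of $\gr\bar R$ are generated by the lowest weight parts of finitely many homogeneous relations $q(\bar f)=0$. Each of these lifts to a relation $q(f)=s\,r(f,s)$.

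Now replace $\A$ by $\A-\Lambda F$ with $\Lambda\gg0$. This lowers the weights in degree $j$ by $\Lambda j$ and does not change $\DF(\A)$. Every monomial of $s\,r$ then has higher weight than every monomial of $q$. So there is a surjection $(\gr\bar R)[s]\to\gr R$, which is an isomorphism by counting dimensions. The resulting test configuration for $X$ has total weight $\sum_{j\le k}\bar w_j$ in degree $k$, and total weight $\bar w_k$ on $\D_0$. Thus
$$b_0=\frac{\bar b_0}{n+1},\qquad b_1=\frac{\bar b_0}2+\frac{\bar b_1}n,\qquad \tilde b_0=\bar b_0 .$$
Since $\DF(\A)=((n-1)\sigma\bar b_0-2\bar b_1)/(na_0)$ and $E(\A)=\bar b_0/(na_0)$, formula (\ref{fut}) becomes
\begin{equation}\label{lift}
\DF_\beta=\DF(\A)-\frac n{n+1}(\beta-\beta_*)E(\A).
\end{equation}
Hence the pair is K-unstable with angle $\beta_*$ if $(D,L)$ is K-unstable.

The choice $\A=L-F$ gives the degeneration to the cone over $D$. It has $J=n/(n+1)$ and $\DF_\beta=(\beta-\beta_*)J$. This proves the last sentence of (1) and the equality case of (2).

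\subsection*{The counterexamples}
Let $C$ be a curve of genus $g_C$, and let $P_1,P_2$ be disjoint effective divisors on $C$ of degrees $1$ and $b\ge1$. Put
$$A_1=\O(P_1),\quad A_2=\O(P_2),\quad A_3=\dots=A_n=M:=\O(P_1+P_2).$$
Let $X=\P(\bigoplus A_i)$ be the bundle of one-dimensional quotients, with the ample line bundle $L=\O(1)$. The canonical sections $s_1,s_2$ of $A_1,A_2$ give a nowhere vanishing section $s=s_1+s_2$ of $\bigoplus A_i$, with cokernel $M^{\oplus(n-1)}$. The corresponding divisor $D\in|L|$ is $C\times\P^{n-2}$, polarized by $M\boxtimes\O(1)$. So it has a product cscK metric. We have
$$V=(n-1)(b+1),\qquad \sigma=n-2-\frac{2g_C-2}V .$$
Every rational $\sigma\le n-2$ occurs, with $V$ arbitrarily large.

Fix $i$, let $e=\deg A_i$, and give weight $-1$ to $A_i$ and weight $0$ to the other summands. The space $H^0(X,kL)$ is the sum of the spaces $H^0(C,\bigotimes A_j^{k_j})$ over $\sum k_j=k$. The averages of $k_i$, of $k_i^2$, and of $k_ik_j$ for $j\ne i$ are
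$$\frac kn,\qquad \frac{k(2k+n-1)}{n(n+1)},\qquad \frac{k(k-1)}{n(n+1)} .$$
By Riemann--Roch on $C$, the total weight divided by $k\,h^0(X,kL)$ is
$$-\frac{k(V+e)+ne-V+(n+1)(1-g_C)}{(n+1)\,(kV+n(1-g_C))}=F_0+\frac{F_1}k+\cdots,$$
where
$$F_0=-\frac{V+e}{(n+1)V},\qquad 2F_1=\frac{(V-ne)(n-\sigma)}{(n+1)V}.$$
The divisor $\D_0$ is cut out by the lowest weight component of $s$. If that weight is $\chi$, then $\tilde b_0=(n+1)b_0-\chi a_0$, and so
\begin{equation}\label{example}
\DF_\beta=-2F_1+(1-\beta)(F_0-\chi).
\end{equation}
For $i=1$ we have $e=1$ and $\chi=-1$, which gives
$$(n+1)V\cdot\DF_\beta=\sigma(V-n)+n^2-1-\beta(nV-1).$$
If $\sigma<0$ and $V$ is large, this is negative for all $\beta\ge0$. For instance one can take $n=2$, $g_C=3$ and $b=8$. This proves (3).

\subsection*{Slicing a test configuration}
We turn to the lower bounds, and assume from now on that $\sigma\ge0$. Fix a test configuration $\L=L+Z$ on a model $\X$. Adding a multiple of $F$ changes neither $\DF_\beta$ nor $J$, so we may assume that $\L$ is nef and $Z\ge\X_0$. Write $\pi^*D=\D+Y_D$. For $0<t\le1$ put
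$$\L_t=\L-(1-t)\D=tL+Z_t,\qquad Z_t=Z+(1-t)Y_D,\qquad \M_t=\L_t/t .$$
Since $Z_t\ge\X_0$, the class $\M_t$ is big and $\mathbf B_+(\M_t)\subset\X_0$.

Let $T_t$ be the supremum of the weights in $\M_t$ of the effective divisors $\Sigma\sim_\Q L$ that do not contain $D$. Put
$$E_t=\frac{G(\M_t)}{nV},\qquad J_t=T_t-E_t,\qquad g(t)=tE_t,\qquad h(t)=tT_t .$$

For $p$ large and divisible, the system $|pL+\lfloor pZ_t/t\rfloor|$ has vertical base locus. Resolve it on a higher model $\X_p$, and let $p\N_p$ be its moving part. Then $\N_p=L+Y_p$, where $Y_p$ lies between the pullbacks of $\X_0$ and $Z_t/t$. Its restriction $\A_p$ to the strict transform $\D_p$ is a semiample test configuration for $(D,L)$. By (V2) and the description of sections by weights,
\begin{equation}\label{approx}
E(\A_p)\to E_t,\qquad T(\A_p)\to T_t .
\end{equation}
In particular $0\le g\le h$.

Both $g$ and $h$ are concave. For $h$, take convex combinations of the divisors $t\Sigma$. For $g$, apply (V2) to convex combinations of the classes $t\N_p$ and use the concavity of $E$. Moreover
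\begin{equation}\label{suph}
\sup h=T(\L).
\end{equation}
The inequality $h\le T(\L)$ is seen along the strict transform of $X\times\{0\}$. Conversely, a divisor of weight $T(\L)$ in $\L$ can be written $(1-t)D+t\Sigma$ with $D\not\subset\Sigma$, and then $h(t)\ge T(\L)$. If $t=0$, this holds in the limit.

By (V3), for fixed $\tau>0$ and small $\eps\ge0$,
$$\vol(\L+\eps\K)-\vol(\L_\tau+\eps\K)=(n+1)\int_\tau^1G(\L_t+\eps\K)\,dt .$$
Setting $\eps=0$ and letting $\tau\to0$ gives the first of the identities
\begin{equation}\label{Eg}
E(\L)=n\int_0^1t^{n-1}g\,dt,\qquad \D\cdot\L^n=nVg(1).
\end{equation}
The second is (V3) for $\xi=\L$. Differentiating at $\eps=0$, which is justified by (V1), gives
$$\K\cdot\L^n-\langle\L_\tau^n\rangle\cdot\K=\int_\tau^1t^{n-1}\,\partial_\K G(\M_t)\,dt .$$
For large $N$ the classes $N(L+F)\pm\K$ are big and $Z_\tau\le N\X_0$ for all $\tau$. Hence
$$|\langle\L_\tau^n\rangle\cdot\K|\le N(\tau L+NF)^n\cdot(L+F)=O(\tau^{n-1}),$$
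which tends to $0$ as $\tau\to0$. Define
$$\rho(t)=t\Big(\frac{\partial_\K G(\M_t)}{nV}+(n-1)\sigma E_t\Big).$$
Substituting in (\ref{int}), we find
$$\DF_{\beta_*}=n\int_0^1t^{n-2}\rho\,dt+\sigma\Big(\int_0^1\big(n(n+1)t^{n-1}-n(n-1)t^{n-2}\big)g\,dt-g(1)\Big).$$
The function $g$ is bounded, concave, and continuous at $1$. Two integrations by parts give
\begin{equation}\label{formula}
\DF_{\beta_*}=n\int_0^1t^{n-2}\rho\,dt+\sigma\int_0^1t^n(1-t)\,(-g'') ,
\end{equation}
where $-g''$ is a positive measure. The next two lemmas estimate $\rho$. They are proved at the end of the section.

\begin{lem}\label{lemA}
Let $\delta\ge0$, and suppose $\DF\ge\delta J$ for all test configurations of $(D,L)$. Then $\rho\ge\delta(h-g)$.
\end{lem}

\begin{lem}\label{lemB}
Suppose $D\not\cong\P^{n-1}$. There is $C_0>0$, depending only on $(X,D)$, such that whenever $t\le1/2$ and $h(2t)>h(t)$,
$$\rho(t)\ge\tfrac14\big(h(2t)-h(t)\big)-C_0\big(h(t)-g(t)\big).$$
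\end{lem}

Lemma \ref{lemA} with $\delta=0$ and formula (\ref{formula}) show that $\DF_{\beta_*}\ge0$ if $(D,L)$ is K-semistable. This completes the proof of (1).

Now suppose $(D,L)$ is uniformly K-stable, so that $D\not\cong\P^{n-1}$. Put
$$Q=\int_0^1t^{n-2}(h-g)\,dt+\int_0^{1/2}t^{n-2}\big(h(2t)-h(t)\big)_+dt .$$
Where Lemma \ref{lemB} applies, add a small fixed multiple of it to Lemma \ref{lemA}. By (\ref{formula}) we obtain
\begin{equation}\label{gain}
\DF_{\beta_*}\ge c\,Q ,
\end{equation}
with $c>0$ independent of the test configuration.

Let $\phi$ be the continuous extension of $T(\L)-h$ from $(0,1)$ to $[0,1]$. It is convex and nonnegative, and by (\ref{suph}) it vanishes at some $t_0\in[0,1]$. Put $\alpha=T(\L)-g(1)$, so that $\alpha\ge\phi(1)$. On $[t_0,1]$, convexity gives $\phi(t)\le\alpha t$. For $t\le t_0/2$ it gives $\phi(2t)\le(1-t)\phi(t)$, that is, $t\phi(t)\le h(2t)-h(t)$. As $\phi$ is nonincreasing on $[0,t_0]$,
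$$\int_0^{t_0}t^{n-1}\phi\,dt\le2^n\int_0^{t_0/2}t^{n-1}\phi\,dt\le2^n\int_0^{t_0/2}t^{n-2}\big(h(2t)-h(t)\big)dt .$$
Using (\ref{Eg}) we conclude that
$$J(\L)=n\int_0^1t^{n-1}(\phi+h-g)\,dt\le\frac n{n+1}\,\alpha+n2^nQ .$$
Finally, (\ref{int}) and (\ref{Eg}) give $\DF_\beta=\DF_{\beta_*}+n(\beta-\beta_*)(\alpha-J)$. So for $\beta\ge\beta_*$,
$$\DF_\beta\ge cQ+(\beta-\beta_*)\big(J-n(n+1)2^nQ\big).$$
This proves (2), with $\eps_0=c/(n(n+1)2^n)$. It remains to prove the lemmas.

\subsection*{Proof of Lemma \ref{lemA}}
Fix $t$, and let $\eps>0$ be rational and so small that $L+\eps(K_X+D)$ is ample.

\emph{Step 1.} We apply (HM) on $\X_p$. Take $S=\D_p$, and let $\Delta\sim_\Q2F+\N_p/\eps$ be a small multiple of a general member of a free linear system. Then
$$\eps(K_{\X_p}+S+\Delta)\sim_\Q\N_p+\eps(K_{\X_p/\P^1}+\D_p).$$
By (\ref{disc}) the stable base locus of this class is vertical, and so is $\mathbf B_+(\Delta)$. Thus (HM) applies. Pushing the extended sections forward to $\X$, we get
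\begin{equation}\label{ext}
G(\M_t+\eps\K)\ge\vol(\A_p+\eps K_{\D_p/\P^1}).
\end{equation}

\emph{Step 2.} Write $\A=\A_p$ and $K=K_{\D_p/\P^1}$. We claim that
\begin{equation}\label{step}
\vol(\A+\eps K)\ge\A^n+\eps nV\big(\delta J(\A)-(n-1)\sigma E(\A)\big)-O(\eps^2).
\end{equation}
Here and below the implied constants are independent of $p$. The lemma follows from (\ref{approx}), (\ref{ext}) and (\ref{step}) by letting first $p\to\infty$ and then $\eps\to0$.

Choose an integer $a>0$ such that $\Theta=aL-K_D$ is ample on $D$. The class $\A+\eps(K+\Theta)$ is the sum of the semiample class $\A+a\eps L$ and the effective exceptional divisor $\eps(K-K_D)$. It also equals $\eps(K_{\D_p}+\Delta')$ for a klt boundary $\Delta'\sim_\Q2F+\Theta+\A/\eps$. Its section ring is therefore finitely generated \cite{BCHM}. So on a higher model, with relative canonical class $K'$, we can write
$$\A+\eps(K'+\Theta)=\cP+\mathcal E .$$
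Here $\cP$ is semiample, $\mathcal E\ge0$ is vertical, and $\vol(\cP+\mathcal E)=\cP^n$. Differentiating the volume gives $\cP^{n-1}\cdot\mathcal E=0$.

The vertical parts of $\cP$ and $\A$ have the same coefficient along the strict transform of $D\times\{0\}$. By (\ref{basic}),
$$L+F\le\A\le\cP\le(1+a\eps)L+T(\A)F,$$
in the sense that each difference is effective or pseudoeffective. Consequently
$$x=(\A^n)^{1/n},\qquad y=(\cP^n)^{1/n},\qquad \theta=\Theta\cdot\cP^{n-1}$$
are bounded independently of $p$ and $\eps$, and $y\ge x\ge1$.

Put $\Phi(u)=\delta VT(\A)-(\delta+(n-1)\sigma)u/n$. The claim is that $\vol(\A+\eps K)\ge x^n+n\eps\Phi(x^n)-O(\eps^2)$. Now $\cP/(1+a\eps)$ is a test configuration for $(D,L)$. The hypothesis and (\ref{intD}) give $K'\cdot\cP^{n-1}\ge\Phi(y^n)-O(\eps)$. By the Khovanskii--Teissier inequality $\cP^{n-1}\cdot\A\ge y^{n-1}x$, so
\begin{equation}\label{KT}
y^{n-1}(y-x)\ge\cP^{n-1}\cdot(\cP-\A)\ge\eps\big(\theta+\Phi(y^n)\big)-O(\eps^2).
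\end{equation}
On the other hand, Siu's inequality \cite[Theorem 2.2.15]{La} gives
$$\vol(\A+\eps K)\ge\vol(\cP-\eps\Theta)\ge y^n-n\eps\theta .$$
If $y-x\ge N\eps$ for a sufficiently large constant $N$, this already proves the claim. Otherwise $y-x=O(\eps)$, and (\ref{KT}) yields
$$y^n-x^n\ge n\eps\big(\theta+\Phi(x^n)\big)-O(\eps^2).$$
The terms in $\theta$ cancel, and the claim follows. \qed

\subsection*{Proof of Lemma \ref{lemB}}
Put $H_j=K_X+D+jL$. Fix $m$ so large that $H_m$ is ample, $H_m|_D$ embeds $D$ as an intersection of quadrics, and $H_{2m}|_D$ is base point free. In this proof $C$ denotes constants depending only on $(X,D)$. We write $\M=\M_t$.

\emph{Step 1: quadrics.} Suppose $U\subset H^0(X,H_m)$ restricts onto $H^0(D,H_m)$. We show that $U\cdot U\subset H^0(X,2H_m)$ contains a nonzero section vanishing on $D$.

We may assume that the restriction is bijective. If there is no such section, every quadric through $D$ vanishes on $X$. Then $U$ defines a rational map $r:X\dashrightarrow D$, which is regular near $D$ and is the identity on $D$. The base locus of $U$ misses the ample divisor $D$, so it is finite. It is nonempty because $H_m$ is ample and $\dim D<n$.

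If $n=2$, an exceptional curve over a base point dominates $D$, so $D\cong\P^1$. If $n\ge3$, the kernel of $dr$ extends to an invertible subsheaf of $T_X$ whose restriction to $D$ is the normal bundle $L|_D$. By the Lefschetz theorem this subsheaf is isomorphic to $L$. Wahl's theorem \cite{Wa} states that $H^0(X,T_X\otimes L^{-1})\ne0$ forces $(X,L)\cong(\P^n,\O(1))$ when $n\ge2$. In both cases $D\cong\P^{n-1}$, a contradiction.

\emph{Step 2: a mildly singular divisor of high weight.} Fix $r>2m$ with $rL|_D$ very ample, and put $C_1=Vr^{n-1}$. Let $\lambda\ge0$ be rational, with either $\lambda=0$ or $\lambda<T_t-C_1J_t$. We find an effective $\Sigma\sim_\Q L$, not containing $D$ and of weight $\ge\lambda$ in $\M$, such that $(D,2m\Sigma|_D)$ is klt.

For $\lambda=0$ a general $\Sigma$ will do. Otherwise let $W_p^\lambda\subset H^0(D,pL)$ be the image of the sections of weight $\ge p\lambda$ in $p\M$. By the definition of the restricted volume,
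$$\sum_{i\ge0}\dim W_p^{i/p}=(E_t+o(1))\,p\,h^0(D,pL).$$
The terms of the sum are nonincreasing in $i$ and vanish for $i>pT_t$. It follows that
$$\frac{\operatorname{codim}W_p^\lambda}{h^0(D,pL)}\le\frac{J_t}{T_t-\lambda}+o(1).$$
For large $p$ divisible by $r$, the codimension is therefore less than $(p/r)^{n-1}/(n-1)!$. Since $|pL|_D|$ generates jets of order $p/r$ everywhere, at each point of $D$ some element of $W_p^\lambda$ has multiplicity at most $p/r<p/(2m)$. By \cite[9.2.26, 9.5.13]{La}, we may take for $p\Sigma$ the average of the divisors of many general sections of weight $\ge p\lambda$.

\emph{Step 3: lifting.} For $j\in\{m,2m\}$ let $U_j\subset H^0(X,H_j)$ be the space of sections of weight $\ge j\lambda$ in $\K+j\M$. We show that $U_j$ restricts onto $H^0(D,H_j)$.

Take a log resolution $\nu:\hat X\to X$ of $D+\Sigma$ on which the divisors underlying the $v_\Gamma$ appear, and let $\hat D$ be the strict transform of $D$. Let $j'<j$ be rational and close to $j$. By Kawamata--Viehweg vanishing, the restriction
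$$H^0\big(\hat X,K_{\hat X}+\hat D+jL-\lfloor j'\nu^*\Sigma\rfloor\big)\longrightarrow H^0\big(\hat D,K_{\hat D}+jL-\lfloor j'\nu^*\Sigma\rfloor\big)$$
is onto. The target is $H^0(D,H_j)$ by Step 2. An element of the source is a section $f$ of $H_j$ satisfying
$$\ord_Pf+A(P)\ge\lfloor j'\ord_P\Sigma\rfloor+1\ge j\ord_P\Sigma$$
for every prime divisor $P\ne\hat D$ on $\hat X$. Hence $v_\Gamma(f)+A(v_\Gamma)\ge j\,v_\Gamma(\Sigma)$ for all $\Gamma$. By (\ref{disc}), $f\in U_j$.

\emph{Step 4: a divisor of higher weight.} Let $\gamma$ be rational with
$$0<\gamma<\frac{h(2t)-h(t)}{2t}.$$
We find an effective $B'\sim_\Q H_{2m}$, not containing $D$, of weight $\ge2m\lambda+\gamma$ in $\K+2m\M$.

By Steps 1 and 3, some nonzero element of $U_m\cdot U_m$ has divisor $2(\ell D+B)$, where $\ell\ge1/2$ and $B\ge0$ does not contain $D$. Intersecting with $L^{n-1}$ gives $\ell\le m-\sigma\le m$. The weight condition says that
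$$\pi^*B+\ell Y_D+Y_\K+\tfrac mtZ_t\ge m\lambda\X_0 .$$
Put $t_1=t(1+\ell/m)\le2t$, and let $\lambda_1<h(t_1)$. There is an effective $\Sigma_1\sim_\Q L$, not containing $D$, with $t_1\pi^*\Sigma_1+Z_{t_1}\ge\lambda_1\X_0$. Multiplying by $m/t$ gives
$$(m+\ell)\pi^*\Sigma_1+\tfrac mtZ_t-\ell Y_D\ge\tfrac mt\lambda_1\X_0 .$$
Adding the two inequalities, we see that $B'=B+(m+\ell)\Sigma_1$ has weight $\ge m\lambda+m\lambda_1/t$ in $\K+2m\M$. By concavity,
$$\tfrac mt\,h(t_1)\ge\tfrac mt\,h(t)+\tfrac\ell t\big(h(2t)-h(t)\big)>m\lambda+\gamma .$$
So it is enough to take $\lambda_1$ close to $h(t_1)$.

\emph{Step 5: the estimate.} Write $H=H_{2m}|_D$, and let $q$ be sufficiently divisible. Let $q\Xi$ be the vertical divisor, on a model of $D$, defined by the ideal $(z^{q\gamma})+\O(-qB'|_D)$. Then $0\le\Xi\le\gamma\D_0$, and $\Xi$ does not contain the strict transform of $D\times\{0\}$.

Consider the sections $z^{-i}u$ with $u\in U_{2m}^q$ and $0\le i\le2m\lambda q$. Consider also the sections $z^{-i}f$, where $f$ defines $qB'$ and $0\le i\le(2m\lambda+\gamma)q$. Together they span a linear subsystem of $q(\K+2m\M)$. By Step 3, its restriction to $\D$ has moving part $q\cR$, where
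$$\cR=H+(2m\lambda+\gamma)F-\Xi .$$
In particular $\cR$ is nef. By (V2),
$$G\big(\M+\eps(\K+2m\M)\big)\ge(\A_p+\eps\cR)^n\ge\A_p^n+n\eps\,\A_p^{n-1}\cdot\cR .$$
Letting $p\to\infty$ and then $\eps\to0$, and using homogeneity, we get
\begin{equation}\label{mix}
\partial_\K G(\M)\ge n\limsup_p\big(\A_p^{n-1}\cdot\cR-2m\,\A_p^n\big).
\end{equation}

Write $T=T(\A_p)$, $J=J(\A_p)$ and $\A=\A_p-TF$. By (\ref{basic}) and monotonicity,
$$-nVJ=\A^n\le\A^{n-1}\cdot L\le0,$$
and $\A^{n-1}\cdot\Theta\le0$ for every nef class $\Theta$ on $D$. Let $\eta>0$ be so small that $L-\eta H$ is ample. Taking $\Theta=L-\eta H$ gives
$$\A^{n-1}\cdot H\ge-nVJ/\eta .$$

The class $\B=L-\eta\Xi=(L-\eta H)+\eta(H-\Xi)$ is relatively nef. We have $L^{n-1}\cdot\Xi=0$. For $i\ge2$ we have $|L^{n-i}\cdot\Xi^i|\le C\gamma$: expand $\Xi^{i-1}=(H-(H-\Xi))^{i-1}$ and use $0\le\Xi\le\gamma\D_0$. Thus $\B^n\ge-C\eta^2\gamma$, and (\ref{basic}) gives
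$$\eta\,\A^{n-1}\cdot\Xi\le C\eta^2\gamma+\A^{n-1}\cdot(L-\A)\le C\eta^2\gamma+nVJ .$$
Fix $\eta$, depending only on $(X,D)$, so that $C\eta\le V/2$. Then $\A^{n-1}\cdot\Xi\le V\gamma/2+CJ$.

Since $L^{n-2}\cdot H=(2m-\sigma)V$ on $D$ and $\A_p^n\le nVT$, these estimates give
$$\A_p^{n-1}\cdot\cR-2m\,\A_p^n\ge V\Big(-(n-1)\sigma T-2m(T-\lambda)+\frac\gamma2\Big)-CJ .$$
Insert this in (\ref{mix}) and use (\ref{approx}). Then let $\lambda$ tend to $\max(0,T_t-C_1J_t)$, and let $\gamma$ tend to its upper bound. As $T_t=E_t+J_t$, the result is
$$\frac{\partial_\K G(\M)}{nV}+(n-1)\sigma E_t\ge\frac{h(2t)-h(t)}{4t}-CJ_t .$$
Multiplying by $t$ proves the lemma, and with it Theorem \ref{main}. \qed

\begin{rmk}\label{sharp}
In the examples above let $n\ge3$ and $i=n$. Then $e=V/(n-1)$ and $\chi=0$, so (\ref{example}) gives $\DF_\beta=n(\beta-\beta_*)/(n^2-1)$. This test configuration comes from a $\C^*$ action preserving $D$, and the inverse action has the opposite invariant. For $0\le\sigma\le n-2$ we thus obtain pairs with $D$ cscK which are K-semistable with angle $\beta_*$ and with no other angle.
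\end{rmk}

\section{Cone metrics}

Under the hypotheses of Corollary \ref{metric}, $(D,L)$ is uniformly K-stable \cite{BDL2,BHJ2}. Also $\beta_*<1$, because $K_X+nL$ is nef unless $(X,L)\cong(\P^n,\O(1))$ \cite{Fu}. So the corollary follows from Theorem \ref{main}(2) and the next proposition. Its proof adapts the argument of C.~Li \cite{Li} to pairs. We use the non-Archimedean notation of \cite{BJ}.

\begin{prop}
Let $0<\beta\le1$. If $(X,D)$ is uniformly K-stable with angle $\beta$, then $c_1(L)$ contains a cscK metric with cone angle $2\pi\beta$ along $D$.
\end{prop}

\begin{proof}
Fix a K\"ahler form $\omega\in c_1(L)$ and a smooth metric on $L$, and put $\nu_\beta=|s|^{2\beta-2}\omega^n$. Up to a constant, the log K-energy is
$$M_\beta(u)=\Ent(\MA(u)\,|\,\nu_\beta)+R_\beta(u).$$
Here $R_\beta$ is a combination of the Monge--Amp\`ere energy and the energy twisted by a smooth form in $c_1(K_X+(1-\beta)D)$. By Zheng \cite{Zh}, the metric exists if $M_\beta$ is coercive. The non-Archimedean version of this functional is
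$$M_\beta(\varphi)=\int A_\beta\,\MA(\varphi)+R_\beta(\varphi),\qquad A_\beta(v)=A_X(v)-(1-\beta)v(D).$$

By base change, the hypothesis gives $M_\beta\ge\delta J$ on test configurations for some $\delta>0$ \cite[Section 8]{BHJ}. Trusiani \cite[Corollary A]{Tr} proved that every $\varphi\in\mathcal E^{1,\mathrm{NA}}$ is a strong limit of test configurations $\varphi_j$ with $\int A_X\MA(\varphi_j)\to\int A_X\MA(\varphi)$. The functionals $R_\beta$ and $J$ are strongly continuous, and $v\mapsto v(D)$ is nonnegative and lower semicontinuous. Hence
\begin{equation}\label{NA}
M_\beta(\varphi)\ge\delta J(\varphi)\quad\text{whenever}\quad\int A_X\MA(\varphi)<\infty .
\end{equation}

Suppose $M_\beta$ is not coercive. It is convex and lower semicontinuous on $\mathcal E^1$, and its sublevel sets meet closed balls in compact sets \cite{BDL1}. So there is a geodesic ray $u_\tau$, with $\sup u_\tau=0$ and $E(u_\tau)=-\tau$, along which $M_\beta$ is bounded above; see \cite[Section 2]{BJ}.

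Choose $1-\beta<\kappa<1$. Then $|s|^{-2(1-\beta)/\kappa}$ is integrable, so Jensen's inequality gives
$$\Ent(\,\cdot\,|\nu_\beta)\ge(1-\kappa)\Ent(\,\cdot\,|\omega^n)-C .$$
The ordinary K-energy therefore has finite slope along the ray. By \cite{Li} the ray is maximal, and it corresponds to some $\varphi\in\mathcal E^{1,\mathrm{NA}}$ with $J(\varphi)=1$ and $\int A_X\MA(\varphi)<\infty$. Moreover the slope of $R_\beta(u_\tau)$ is $R_\beta(\varphi)$.

Take a model $\X$ on which $\X_0+\D$ has simple normal crossings. Let $f_\X$ be the piecewise linear function of the vertical divisor $\sum b_\Gamma A_\beta(v_\Gamma)\Gamma$. Choose an $S^1$-invariant function on $\X\setminus\X_0$ which locally differs from $-\sum b_\Gamma A_\beta(v_\Gamma)\log|z_\Gamma|^2$ by a smooth function, where $z_\Gamma$ is a local equation of $\Gamma$. Let $f_\tau$ be its restriction to the fibre over $z=e^{-\tau/2}$. Along a maximal ray, $\int f_\tau\MA(u_\tau)$ has slope $\int f_\X\MA(\varphi)$ \cite[Sections 4--5]{Li}.

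Let $w$ be a local equation of $\D$. The measure $e^{f_\tau}\nu_\beta\wedge|dz/z|^2$ has local density comparable to $|w|^{2\beta-2}\prod|z_\Gamma|^{-2}$. Since $\beta>0$, it follows that $\int_Xe^{f_\tau}\nu_\beta=O(\tau^n)$. Jensen's inequality now gives
$$\liminf_{\tau\to\infty}\frac{\Ent(\MA(u_\tau)\,|\,\nu_\beta)}\tau\ge\int f_\X\MA(\varphi).$$

Let $r_\X$ be the retraction onto the dual complex of $\X_0$. Then $f_\X\ge A_X\circ r_\X-(1-\beta)v(D)$, because $Y_D\le\pi^*D$. The functions $A_X\circ r_\X$ increase to $A_X$ as $\X$ varies. So the slope of the entropy is at least $\int A_\beta\MA(\varphi)$. Altogether $M_\beta(\varphi)\le0$, which contradicts (\ref{NA}).
\end{proof}

\end{document}
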